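\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\title{Convergence of the Immersed Boundary Method for an Elastic Curve\\
Moving in Two-Dimensional Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
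\maketitle

\begin{abstract}
We study the immersed boundary method for a closed elastic curve that drives a periodic Stokes flow and is transported by it. The fluid is discretized on a fixed grid of size $h$, the discrete delta function has width proportional to $h$, and time stepping is explicit. We prove that the fully discrete, fully coupled scheme converges on every time interval on which the exact solution is smooth. The error in the position of the curve is at most $Ch(1+|\ln h|)$ in the maximum norm and $Ch$ in $L^1$. The deformation need not be small, and the Lagrangian markers may be arbitrarily dense relative to the grid. The result covers Peskin's finite difference scheme on staggered and collocated grids, as well as finite element versions of the method.
\end{abstract}

\section{Introduction}

We study the Peskin problem
\begin{subequations}\label{eq:peskin}
\begin{equation}\label{eq:stokes}
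-\Delta u+\na p=\int_{\bS}X''(s,t)\,\delta\bigl(\cdot-X(s,t)\bigr)\,ds,
\qquad \dv u=0\quad\text{in }\Om,\qquad \int_\Om u\,dx=0,
\end{equation}
coupled with
\begin{equation}\label{eq:transport}
\partial_tX(s,t)=u\bigl(X(s,t),t\bigr).
\end{equation}
\end{subequations}
Here $\Om=\R^2/\Z^2$ is the periodic box, $\bS=\R/2\pi\Z$, and a prime denotes $\partial_s$. Viscosity and stiffness have been scaled to one. We take as given a solution $X\in C^\infty(\bS\times[0,T];\R^2)$ such that each $X(\cdot,t)$ projects to an embedding of $\bS$ in $\Om$. The existence theory in the whole plane is developed in \cite{LinTong,MRS}. The force in \eqref{eq:stokes} is a measure on the moving curve, and $\na u$ and $p$ jump across that curve.

The immersed boundary method of Peskin \cite{Peskin72,Peskin02} represents the curve by markers $Y_j$, with parameter spacing $H$, and the fluid on a fixed grid of size $h$. One step of length $k$ reads
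\begin{equation}\label{eq:classical}
\begin{gathered}
-\Delta_hu_h^n+\na_hp_h^n=H\sum_j\frac{Y^n_{j+1}-2Y^n_j+Y^n_{j-1}}{H^2}\,\delta_h(\cdot-Y_j^n),
\qquad \dv_hu_h^n=0,\\
Y_j^{n+1}=Y_j^n+kh^2\sum_x u_h^n(x)\,\delta_h(x-Y_j^n),
\end{gathered}
\end{equation}
where $\delta_h$ is a discrete delta function. A finite element version was introduced by Boffi and Gastaldi \cite{BG}, and its stability was studied in \cite{BGH}. First order convergence is routinely observed in computations. Proving convergence for the coupled problem, in which the position of the curve is itself an unknown, has been a long-standing open problem.

A one-dimensional model was analyzed by Beyer and LeVeque \cite{BL}. Mori \cite{Mori} proved convergence of the velocity for a given force on a given curve in the periodic box, and applied this to a small-amplitude dynamic model. Further estimates for a given curve appear in \cite{LiuMori12,LiuMori14,SS}. The work closest to ours is that of Tong \cite{Tong}. He considers the nonlinear problem with a mollified delta function and proves error estimates as its width tends to zero, but the fluid is not discretized. Milewski and Peskin \cite{MP} prove convergence for a particle in a Navier--Stokes fluid, with a mollifier that is part of the continuous model. A boundary integral method for interfacial Stokes flow, which has no fluid grid, is analyzed in \cite{ASZ}. We know of no convergence proof for \eqref{eq:classical}, or for its finite element version, as an approximation of \eqref{eq:peskin}.

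Let $Y^n$ be the polygon through the markers and put $\ell_h:=1+|\ln h|$. For $H\le Ch$ and $k\le c_0h$ we prove
\[
\max_n\|Y^n-X(t_n)\|_{L^\infty(\bS)}\le Ch\ell_h,
\qquad
\max_n\|Y^n-X(t_n)\|_{L^1(\bS)}\le Ch;
\]
see Theorem~\ref{thm:main}. The tangent vector and the velocity gradient converge in $L^2$ with order $h^{1/2}$. The velocity converges in $L^1(\Om)$ with order $h\ell_h$, uniformly in time; see Corollary~\ref{cor:velocity}. There is no lower bound on $H$. This matters because in practice one takes the markers denser than the grid, and the discrete fluid then need not damp the shortest waves on the curve.

Our trace estimates use tools from, and our duality argument resembles, the analysis of curve-supported controls by Leykekhman and Vexler \cite{LV}. They measure errors with a regularized distance to the curve. They apply duality and a local estimate at every point of the curve, and then integrate along it by Fubini's theorem \cite[Corollary~2.2, Theorem~4.6]{LV}. This yields an $L^1$ error of almost twice the order of the error in the stronger norm. They also control traces by a logarithmic discrete Sobolev inequality. Their curve is fixed, and their equation is linear.

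For a moving curve we use a weight that depends on the error itself. With $e$ the position error, we set
\[
\rho(s):=|e(s)|+h+\|e'\|_{L^2(\bS)}^2 .
\]
A tube of variable width $C\rho$ contains both curves. We prove trace inequalities on the discrete curve, which is not known to be embedded; see Lemma~\ref{lem:trace}. We also construct a discrete comparison velocity that approximates a smooth field in this tube; see Lemma~\ref{lem:comparison}. An energy argument then bounds the \emph{square} of the energy error by the area of the tube; see Lemma~\ref{lem:energy}. A pointwise duality estimate, Lemma~\ref{lem:dual}, integrated along the curve, bounds that area by the square of the energy error. The two bounds combine into a linear Gronwall inequality.

Three further ideas are borrowed. Adapting the comparison velocity to the error in the interface is used for weak--strong uniqueness by Fischer and Hensel \cite{FH}. The identification of the principal part of \eqref{eq:peskin} with $-\frac14(-\partial_s^2)^{1/2}$ is from \cite{LinTong,MRS}. Our hypotheses on the fluid solver are modeled on the gradient discretisation method \cite{GDM}.

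Section~\ref{sec:curve} fixes the geometry, and Section~\ref{sec:regularity} gives weighted bounds for flows driven by a force on the curve. Section~\ref{sec:approx} describes the scheme and proves the auxiliary estimates. Section~\ref{sec:error} contains the convergence proof. The hypotheses on the fluid solver are checked in the appendix.

\section{Preliminaries on the curve}\label{sec:curve}

We write $|x-y|$ and $|s-s'|$ for the distances on $\Om$ and $\bS$. The $L^2$ inner products on $\Om$ and $\bS$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$, and $\|\cdot\|_p$ is the norm of $L^p(\bS)$. Constants depend only on $X$, $T$, and the constant $C_0$ of Section~\ref{sec:approx}. The notation $a\simeq b$ means $ca\le b\le Ca$.

Fix a time, suppress it from the notation, and put $\gamma=X(\bS)$ and $d_\gamma=\operatorname{dist}(\cdot,\gamma)$. By compactness, the following facts hold uniformly in time. There is $c_X>0$ with
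\begin{equation}\label{eq:chord}
|X(s)-X(s')|\ge c_X|s-s'| .
\end{equation}
If $\nu$ is a unit normal, then for some $d_0>0$ the map
\[
(s,d)\mapsto X(s)+d\,\nu(s)
\]
is a diffeomorphism of $\bS\times(-d_0,d_0)$ onto $\{d_\gamma<d_0\}$. The derivatives of this map and of its inverse $x\mapsto(s(x),d(x))$ are bounded, and $|d(x)|=d_\gamma(x)$.

\begin{lemma}\label{lem:kernel}
For $0<\delta\le T+1$ and $x\in\Om$,
\[
\int_\bS\frac{ds}{\delta+|x-X(s)|}\le C(1+|\ln\delta|),
\qquad
\int_\bS\frac{ds}{(\delta+|x-X(s)|)^2}\le\frac{C}{\delta+d_\gamma(x)} .
\]
Moreover, $\|(\delta+d_\gamma)^{-1}\|_{L^2(\Om)}\le C\delta^{-1/2}$.
\end{lemma}

\begin{proof}
Let $X(s^*)$ be a point of $\gamma$ nearest to $x$. Then $|x-X(s)|$ is at least $d_\gamma(x)$ and at least $\frac12|X(s)-X(s^*)|$. By \eqref{eq:chord}, it is at least $c(d_\gamma(x)+|s-s^*|)$, which gives the first two bounds. The last one follows by integration in the coordinates $(s,d)$.
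\end{proof}

\section{Flows driven by the curve and their regularity}\label{sec:regularity}

For a smooth density $\phi:\bS\to\R^2$ put $\bar\phi=\int_\bS\phi\,ds$. The \emph{flow of $\phi$} is the pair $(w,q)$, with zero means, that satisfies $\dv w=0$ and
\begin{equation}\label{eq:flow}
(\na w,\na y)-(q,\dv y)=\langle\phi,y\circ X\rangle-\bar\phi\cdot\int_\Om y\,dx
\qquad\forall y\in H^1(\Om)^2 .
\end{equation}
It is given by
\[
w(x)=\int_\bS G(x-X(s))\phi(s)\,ds,\qquad q(x)=\int_\bS Q(x-X(s))\cdot\phi(s)\,ds .
\]
The periodic kernels $G$ and $Q$ are smooth away from the origin. Near it they differ by smooth functions from
\[
G_0(x)=\frac1{4\pi}\Bigl(-\ln|x|\,\mathrm{Id}+\frac{x\otimes x}{|x|^2}\Bigr),
\qquad Q_0(x)=\frac{x}{2\pi|x|^2}.
\]
The exact solution $(u,p)$ is the flow of $X''$.

Let $\Lambda=(-\partial_s^2)^{1/2}$ and $P_\delta=e^{-\delta\Lambda}$ on $\bS$. The kernel of $P_\delta$ is
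\[
\pi_\delta(s)=\frac1{2\pi}\,\frac{\sinh\delta}{\cosh\delta-\cos s}.
\]
It is positive, has integral one, and satisfies $|\pi_\delta^{(l)}(s)|\le C(\delta+|s|)^{-1-l}$ for $l\le2$ and $0<\delta\le T+1$. We use two kinds of densities, each with a weight $\sigma$ on $\Om$:
\begin{subequations}\label{eq:cases}
\begin{align}
\phi&=X'', & \sigma(x)&=1,\label{eq:case1}\\
\phi&=\pi_\delta(\cdot-s_0)\,b, & \sigma(x)&=\delta+|x-X(s_0)|,\label{eq:case2}
\end{align}
\end{subequations}
where $s_0\in\bS$, $b$ is a unit vector, and $0<\delta\le T+1$. In integrals over $\bS$, $\sigma$ stands for $\sigma\circ X$. In both cases $\sigma$ is bounded and $1$-Lipschitz, and
\begin{equation}\label{eq:density}
\|\phi\|_1\le C,\qquad |\phi^{(l)}(s)|\le C\sigma(X(s))^{-1-l},\quad l=0,1,2 .
\end{equation}

We need the following classical theorem of Miranda \cite{Miranda}. Let $\kappa$ be smooth on $\R^2\setminus\{0\}$, odd, and homogeneous of degree $-1$. Let $\Gamma$ be a smooth simple closed curve and let $\mu\in C^{1,\alpha}(\Gamma)$, $0<\alpha<1$. Then $\int_\Gamma\kappa(\cdot-y)\mu(y)\,d\mathcal H^1(y)$ is of class $C^{1,\alpha}$ up to $\Gamma$ from either side. Its norm is at most $C\|\mu\|_{C^{1,\alpha}(\Gamma)}$, where $C$ is controlled by $\kappa$, $\alpha$, and the $C^3$ and chord--arc bounds of $\Gamma$.

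\begin{lemma}[Weighted regularity]\label{lem:regularity}
In both cases \eqref{eq:cases}, $w$ is Lipschitz continuous on $\Om$, and on $\Om\setminus\gamma$
\[
|w|+|\na w|+|q|\le C\sigma^{-1},\qquad |D^2w|+|\na q|\le C\sigma^{-2}.
\]
\end{lemma}

\begin{proof}
Fix $x\notin\gamma$ and put $r=c\,\sigma(x)$. We take $c$ so small that $\sigma\simeq\sigma(x)$ on $B_{2r}(x)$ and $\gamma\cap B_{2r}(x)$ lies in one short arc. Let $\chi$ be a standard cutoff that equals one on $B_r(x)$ and is supported in $B_{2r}(x)$. Split $\phi$ into $(\chi\circ X)\phi$ and the remainder.

The remainder is supported at distance at least $r$ from $x$ and is bounded in $L^1$. At $x$, it therefore contributes at most $C(1+|\ln r|)$ to $w$, at most $Cr^{-1}$ to $\na w$ and $q$, and at most $Cr^{-2}$ to their derivatives.

For the first part, the smooth parts of the kernels contribute $O(1)$. The contribution of $G_0$ to $w(x)$ is at most $Cr^{-1}\int_0^{Cr}(1+|\ln t|)\,dt\le Cr^{-1}$. For $\na G_0$ and $Q_0$, dilate by $1/r$. The dilated arc lies on a closed curve with uniform bounds, and by \eqref{eq:density} the dilated density has $C^2$ norm at most $C/r$. Miranda's theorem gives the bound $C/r$ for $\na w$ and $q$, and after scaling back the bound $C/r^2$ for their derivatives. Finally, $w$ is continuous across $\gamma$, because $G$ has only a logarithmic singularity.
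\end{proof}

\begin{lemma}[Principal part]\label{lem:principal}
The flow of any smooth $\phi$ satisfies $\|(w\circ X)''+\tfrac14\Lambda\phi\|_\infty\le C\|\phi\|_1$.
\end{lemma}

\begin{proof}
Near the diagonal, $X(s)-X(s')=(s-s')m(s,s')$ with $m$ smooth and nonvanishing. Hence
\[
G(X(s)-X(s'))+\frac1{4\pi}\ln\Bigl|2\sin\frac{s-s'}2\Bigr|\,\mathrm{Id}
\]
is smooth on $\bS\times\bS$. Convolution with $-\frac1{4\pi}\ln|2\sin\frac s2|$ multiplies $e^{ijs}$ by $1/(4|j|)$ for $j\ne0$. Differentiating twice proves the lemma.
\end{proof}

\section{Immersed boundary approximation}\label{sec:approx}

Let $V_h$ be a finite-dimensional space of discretely divergence-free velocities that contains the constant vectors. We are given two linear maps, an interpolation $J:V_h\to W^{1,\infty}(\Om)^2$ and a discrete gradient $D_h:V_h\to L^\infty(\Om)^{2\times2}$. The map $J$ preserves constants, and the kernel of $D_h$ consists of the constants. Put $\|v\|_h=\|D_hv\|_{L^2(\Om)}$.

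Fix $C_0\ge1$, and let $\osc_hf(x)$ be the essential oscillation of $f$ on $B_{C_0h}(x)$. We assume the following.
\begin{itemize}
\item[(A1)] For $v\in V_h$ and almost every $x$,
\[
|\na Jv(x)|\le C_0h^{-1}\|D_hv\|_{L^2(B_{C_0h}(x))}.
\]
\item[(A2)] For every divergence-free $w\in W^{1,\infty}(\Om)^2$ there is $\Pi w\in V_h$ such that, almost everywhere,
\[
|D_h\Pi w-\na w|+|\na(J\Pi w-w)|+h^{-1}|J\Pi w-w|\le C_0\osc_h\na w .
\]
\item[(A3)] For $v\in V_h$, a bounded matrix field $\Sigma$, and a bounded function $q$,
\[
|(\Sigma,\na Jv-D_hv)|+|(q,\dv Jv)|\le C_0\int_\Om(\osc_h\Sigma+\osc_hq)\,|D_hv|\,dx .
\]
\end{itemize}
Appendix~\ref{app} shows that these conditions hold for \eqref{eq:classical} and for standard finite element pairs.

Let $H=2\pi/M$, $s_j=jH$, $t_n=nk$, and $N=\lfloor T/k\rfloor$. We always assume
\[
H\le C_0h,\qquad k\le h .
\]
Let $I$ denote piecewise linear interpolation at the points $s_j$. We shall use that $(If)'$ is the $L^2$ projection of $f'$ onto piecewise constants. For a polygon $Y=IY$ with vertices $Y_j=Y(s_j)$, define
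\[
Ev:=I(Jv\circ Y),\qquad v\in V_h ,
\]
and write $E^n$ when $Y=Y^n$. Starting from $Y^0=IX(\cdot,0)$, the scheme determines $u_h^n\in V_h$ and $Y^{n+1}$ by
\begin{subequations}\label{eq:scheme}
\begin{gather}
(D_hu_h^n,D_hv)=-\langle (Y^n)',(E^nv)'\rangle\quad\forall v\in V_h,
\qquad\int_\Om Ju_h^n\,dx=0,\label{eq:scheme1}\\
Y^{n+1}=Y^n+kE^nu_h^n.\label{eq:scheme2}
\end{gather}
\end{subequations}
The right-hand side of \eqref{eq:scheme1} vanishes on constants, so $u_h^n$ exists and is unique. By summation by parts, that right-hand side equals
\[
H\sum_jH^{-2}(Y^n_{j+1}-2Y^n_j+Y^n_{j-1})\cdot Jv(Y^n_j).
\]
Thus \eqref{eq:scheme} is \eqref{eq:classical} with the pressure eliminated.

\subsection{The weight function}

For the rest of this section we fix one time level and drop its index. Put
\[
e:=Y-IX,\qquad \eta:=h+\|e'\|_2^2,\qquad \rho(s):=|e(s)|+\eta,\qquad \cA:=\eta+\|e\|_1 .
\]
We work under the a priori hypothesis
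\begin{equation}\label{eq:small}
\cA\le h^{4/5},
\end{equation}
and take $h$ sufficiently small. No constant below depends on the ratio $\cA/h$. The Gagliardo--Nirenberg inequality $\|e\|_\infty\le C(\|e\|_1+\|e\|_1^{1/3}\|e'\|_2^{2/3})$ gives
\begin{equation}\label{eq:rho-size}
\|\rho\|_\infty\le C\cA^{2/3}\le h^{1/2},\qquad \|\rho\|_1\le C\cA,\qquad \ell_h\cA\le1 .
\end{equation}
We extend $\rho$ to $\{d_\gamma<d_0\}$ by $\rho(x)=\rho(s(x))$ and define the tubes
\[
\cN_K:=\{x:\ d_\gamma(x)<d_0,\ d_\gamma(x)\le K\rho(x)\}.
\]
Their area is at most $CK\cA$.

\begin{lemma}\label{lem:weight}
The weight $\rho$ has the following properties, with constants that may depend on $K\ge1$.
\begin{itemize}
\item[(i)] If $|s-s'|\le K\rho(s)$, then $\rho(s')\simeq\rho(s)$.
\item[(ii)] If $|x-X(s)|\le K\rho(s)$, then $\rho(x)\simeq\rho(s)$, and $x\in\cN_{K'}$ for some $K'=K'(K)$.
\item[(iii)] If $|s-s_j|\le H$, then $|Y(s)-X(s)|+|Y_j-X(s)|\le C\rho(s)$.
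\item[(iv)] There is a smooth function $\tilde\rho\simeq\rho$ on $\bS$ with $|\tilde\rho'|\le C$ and $|\tilde\rho''|\le C/\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:holder}
|\rho(s)-\rho(s')|\le\eta^{1/2}|s-s'|^{1/2}.
\end{equation}
In case (i) the right-hand side is at most $\frac12\rho(s)+\frac K2\eta$. Since $\eta\le\min\{\rho(s),\rho(s')\}$, this proves (i). In case (ii), \eqref{eq:chord} gives $|s(x)-s|\le2K\rho(s)/c_X$, so (i) applies. Property (iii) follows from (i) and $H\le C_0\rho$.

For (iv), regard $\rho$ as a periodic function on $\R$ and set
\[
\frac1{\tilde\rho(s)}:=\int_\R\frac{ds'}{\rho(s')^2+(s-s')^2}.
\]
By \eqref{eq:holder}, the denominator is comparable to $\rho(s)^2+(s-s')^2$. Hence $\tilde\rho\simeq\rho$. Differentiation under the integral gives $|(1/\tilde\rho)^{(l)}|\le C\rho^{-1-l}$ for $l=1,2$, and (iv) follows.
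\end{proof}

\subsection{Weighted trace inequalities}

The next lemma compares the values of a discrete velocity on the two curves. Set
\[
\beta_v(s):=|Ev(s)-Jv(X(s))| .
\]

\begin{lemma}\label{lem:trace}
For all $v\in V_h$,
\begin{subequations}
\begin{align}
\|\beta_v\|_1&\le C\cA^{1/2}\|v\|_h,\label{eq:trace1}\\
\|\beta_v\|_2^2&\le C\bigl(\|\rho\|_\infty+\ell_h\eta\bigr)\|v\|_h^2,\label{eq:trace2}\\
\|(Ev)'\|_2^2&\le Ch^{-2}\eta\,\|v\|_h^2.\label{eq:inverse}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Define the good set
\[
\cG:=\{s\in\bS:\ |e(s)-e(s')|\le\tfrac12c_X|s-s'|\ \text{ for all }s'\in\bS\}.
\]
On its complement, the uncentered maximal function of $|e'|$ exceeds $c_X/2$. The Hardy--Littlewood inequality therefore gives
\begin{equation}\label{eq:bad}
|\bS\setminus\cG|\le C\|e'\|_2^2\le C\eta .
\end{equation}
For $s\in[s_j,s_{j+1})$, let $Z(s)$ denote one of $X(s)$, $Y(s)$, $Y_j$, $Y_{j+1}$, with the same choice for all $s$. If $s,s'\in\cG$, then $|Z(s)-Z(s')|\ge\frac12c_X|s-s'|-Ch$ by \eqref{eq:chord}. We obtain the local length estimate
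\begin{equation}\label{eq:length}
|\{s\in\cG:\ |Z(s)-x|<r\}|\le Cr\qquad\text{for all }x\in\Om,\ r\ge h .
\end{equation}

Put $y=Jv$ and $g=|D_hv|$. By (A1) and Fubini's theorem,
\begin{equation}\label{eq:local}
h\|\na y\|_{L^\infty(B_h(x))}\le C\|g\|_{L^2(B_{Ch}(x))},
\qquad
\|\na y\|_{L^2(B_r(x))}\le C\|g\|_{L^2(B_{Cr}(x))}\quad(r\ge h).
\end{equation}
The value $Ev(s)$ is a convex combination of $y(Y_j)$ and $y(Y_{j+1})$. By Lemma~\ref{lem:weight}(iii) and the standard bound of an oscillation by a Riesz potential \cite[Lemma~7.16]{GT},
\begin{equation}\label{eq:riesz}
\beta_v(s)\le C\sum_Z\int_{B_{C\rho(s)}(Z(s))}\frac{|\na y(x)|}{|x-Z(s)|}\,dx .
\end{equation}
Use the first bound in \eqref{eq:local} on $B_h(Z(s))$ and the Cauchy--Schwarz inequality outside this ball. This gives the discrete Sobolev inequality
\begin{equation}\label{eq:sobolev}
\|\beta_v\|_\infty\le C\ell_h^{1/2}\|v\|_h .
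\end{equation}

Next split the ball in \eqref{eq:riesz} into $B_h(Z(s))$ and dyadic annuli. With $r$ running through $h,2h,4h,\dots$, we obtain
\[
\beta_v(s)\le C\sum_Z\sum_{r\le C\rho(s)}\|g\|_{L^2(B_r(Z(s)))}.
\]
Since $\sum_{r\le C\rho(s)}r^{1/2}\le C\rho(s)^{1/2}$, it follows that
\[
\frac{\beta_v(s)^2}{\rho(s)}\le C\sum_Z\sum_{r\le C\rho(s)}\bigl(r\rho(s)\bigr)^{-1/2}\|g\|^2_{L^2(B_r(Z(s)))}.
\]
We integrate over $\cG$ and exchange the integrations in $s$ and $x$. If $|x-Z(s)|<r\le C\rho(s)$, then $x$ lies in a fixed tube $\cN_K$ and $\rho(s)\simeq\rho(x)$, by Lemma~\ref{lem:weight}. Hence \eqref{eq:length} yields
\begin{equation}\label{eq:good}
\int_\cG\frac{\beta_v^2}{\rho}\,ds
\le C\int_{\cN_K}g(x)^2\sum_{r\le C\rho(x)}\Bigl(\frac r{\rho(x)}\Bigr)^{1/2}dx\le C\|v\|_h^2 .
\end{equation}
Now \eqref{eq:trace2} follows from \eqref{eq:bad}, \eqref{eq:sobolev}, and \eqref{eq:good}. The same three bounds give
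\[
\|\beta_v\|_1\le C\bigl(\|\rho\|_1^{1/2}+\eta\,\ell_h^{1/2}\bigr)\|v\|_h ,
\]
which implies \eqref{eq:trace1} by \eqref{eq:rho-size}.

Finally, $|Y'|\le C+|e'|$ and \eqref{eq:local} give
\[
\|(Ev)'\|_2^2\le\|(y\circ Y)'\|_2^2
\le Ch^{-2}\int_\bS\|g\|^2_{L^2(B_{Ch}(Y(s)))}\bigl(1+|e'(s)|^2\bigr)\,ds .
\]
By Fubini's theorem and \eqref{eq:length}, the integral of $\|g\|^2_{L^2(B_{Ch}(Y(s)))}$ over $\cG$ is at most $Ch\|v\|_h^2$. The remaining terms are at most $C(|\bS\setminus\cG|+\|e'\|_2^2)\|v\|_h^2$. This proves \eqref{eq:inverse}.
\end{proof}

\subsection{A comparison velocity adapted to the error}

Let $(\phi,\sigma)$ be as in \eqref{eq:cases}, and in case \eqref{eq:case2} assume $\delta\ge\|\rho\|_\infty$. Then $\sigma\ge\|\rho\|_\infty\ge h$ in both cases. Since $\sigma$ is $1$-Lipschitz, for each fixed $K$ we have
\begin{equation}\label{eq:sigma}
\sigma(x)\simeq\sigma(x')\qquad\text{whenever }|x-x'|\le K\|\rho\|_\infty .
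\end{equation}

Interpolating the flow $w$ directly would give an error of order one in the derivative along the polygon, because $\na w$ jumps. We therefore first move the kink of $w$ away from both curves.

\begin{lemma}\label{lem:comparison}
There is a fixed $K$ with the following property. Put
\[
\cN:=\cN_K,\qquad \omega_\sigma:=\sigma^{-1}\mathbf 1_\cN+h\sigma^{-2}.
\]
For the flow $(w,q)$ of $\phi$ there is $w^I\in V_h$ such that
\begin{subequations}
\begin{align}
|D_hw^I|+|\na Jw^I|&\le C\sigma^{-1},\label{eq:cmp-a}\\
|D_hw^I-\na w|+|\na(Jw^I-w)|+\osc_h\na w+\osc_hq&\le C\omega_\sigma,\label{eq:cmp-b}\\
|Jw^I-w|&\le C(h+\rho\mathbf 1_\cN)\sigma^{-1}\label{eq:cmp-c}
\end{align}
on $\Om$, and
\begin{equation}\label{eq:cmp-d}
|(Jw^I\circ Y-w\circ X)'|\le C\bigl(|e'|\sigma^{-1}+\rho\,\sigma^{-2}\bigr)\qquad\text{a.e. on }\bS .
\end{equation}
\end{subequations}
\end{lemma}

\begin{proof}
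Since $w$ is divergence free with zero mean, $w=\na^\perp\Psi$ for a periodic function $\Psi$. In tubular coordinates define $\Psi^-=\Psi$ for $d\le0$, and
\[
\Psi^-(s,d):=6\Psi(s,-d)-32\Psi(s,-d/2)+27\Psi(s,-d/3)\qquad\text{for }d>0 .
\]
The derivatives of $\Psi^-$ up to order two match at $d=0$. Thus $W:=\na^\perp\Psi^-$ is of class $C^{1,1}$ near $\gamma$, and $W=w$ on $\gamma$. By Lemma~\ref{lem:regularity} and \eqref{eq:sigma}, on every fixed tube $\cN_K$,
\begin{equation}\label{eq:W}
|\na W|\le C\sigma^{-1},\qquad |D^2W|\le C\sigma^{-2},\qquad
|D^l(\Psi^--\Psi)|\le C|d|^{2-l}\sigma^{-1}\quad(l=0,1,2).
\end{equation}
The last bound holds because $\Psi^--\Psi$ is of class $C^{1,1}$ and vanishes for $d\le0$.

Let $\chi$ be smooth, equal to one on $[-1,1]$, and supported in $[-2,2]$. Set
\[
\zeta(s,d):=\chi\Bigl(\frac{d}{K_1\tilde\rho(s)}\Bigr).
\]
By Lemma~\ref{lem:weight}, we can fix $K_1$ so that, for every $s$, $\zeta=1$ within distance $(C_0+1)h$ of the segment from $X(s)$ to $Y(s)$. We then fix $K$ so that $\cN_K$ contains the $C_0h$-neighborhood of $\operatorname{supp}\zeta$. Lemma~\ref{lem:weight}(iv) gives $|D^l\zeta|\le C\rho^{-l}$ for $l\le2$. Define
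\[
w^\rho:=\na^\perp\bigl(\Psi+\zeta(\Psi^--\Psi)\bigr),\qquad w^I:=\Pi w^\rho .
\]
The field $w^\rho$ is Lipschitz and divergence free. It equals $W$ in the interior of $\{\zeta=1\}$ and $w$ outside $\operatorname{supp}\zeta$. By \eqref{eq:W},
\[
|\na w^\rho|\le C\sigma^{-1},\qquad |w^\rho-w|\le C\rho\,\sigma^{-1}\mathbf 1_\cN .
\]
Together with (A2), this proves \eqref{eq:cmp-a} and \eqref{eq:cmp-c}, and also \eqref{eq:cmp-b} on $\cN$. If $x\notin\cN$, then $B_{C_0h}(x)$ does not meet $\gamma$, and $w^\rho=w$ on this ball. The oscillations there are at most $Ch\sigma^{-2}$ by Lemma~\ref{lem:regularity}, which completes the proof of \eqref{eq:cmp-b}.

On $B_h(Y(s))$, (A2) and \eqref{eq:W} give $|\na(Jw^I-W)|\le Ch\sigma^{-2}$. Therefore
\[
|((Jw^I-W)\circ Y)'|\le Ch\sigma^{-2}(1+|e'|).
\]
Moreover,
\[
(W\circ Y-W\circ X)'=\na W(Y)(Y'-X')+\bigl(\na W(Y)-\na W(X)\bigr)X',
\]
and this is at most $C\sigma^{-1}(|e'|+h)+C\sigma^{-2}\rho$ in modulus. Since $h\le\rho\le\sigma\le C$ and $W\circ X=w\circ X$, we obtain \eqref{eq:cmp-d}.
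\end{proof}

\begin{lemma}[Consistency]\label{lem:consistency}
For $v\in V_h$ let
\[
R_\phi(v):=(D_hw^I,D_hv)-\langle\phi,Ev\rangle+\bar\phi\cdot\int_\Om Jv\,dx .
\]
Then
\begin{equation}\label{eq:consistency}
|R_\phi(v)|\le C\int_\Om\omega_\sigma|D_hv|\,dx+C\int_\bS\frac{\beta_v}{\sigma}\,ds .
\end{equation}
In case \eqref{eq:case1} we write $R:=R_{X''}$, and we have
\begin{equation}\label{eq:R}
|R(v)|\le C\cA^{1/2}\|v\|_h .
\end{equation}
\end{lemma}

\begin{proof}
Taking $y=Jv$ in \eqref{eq:flow}, we find
\[
R_\phi(v)=(D_hw^I-\na w,D_hv)+(\na w,D_hv-\na Jv)+(q,\dv Jv)+\langle\phi,Jv\circ X-Ev\rangle .
\]
Now \eqref{eq:consistency} follows from (A3), \eqref{eq:cmp-b}, and \eqref{eq:density}. For $\sigma=1$ we have $\|\omega_1\|_{L^2(\Om)}\le C\cA^{1/2}$, and \eqref{eq:trace1} gives \eqref{eq:R}.
\end{proof}

\section{Error analysis}\label{sec:error}

At a time level $n$ where \eqref{eq:small} holds, let $u^I$ be the comparison velocity of $u(t_n)$ and put
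\[
\theta:=u_h-u^I\in V_h .
\]
We again omit the index $n$ when possible. Since $\langle(IX)',(Ev)'\rangle=-\langle X'',Ev\rangle$ and $X''$ has zero mean, \eqref{eq:scheme1} gives
\begin{equation}\label{eq:err1}
(D_h\theta,D_hv)=-\langle e',(Ev)'\rangle-R(v)\qquad\forall v\in V_h .
\end{equation}
For $n<N$, \eqref{eq:scheme2} and \eqref{eq:transport} give
\begin{equation}\label{eq:err2}
\frac{e^{n+1}-e^n}{k}=E\theta+\xi,
\end{equation}
where
\[
\xi:=I(Ju^I\circ Y-u\circ X)+I\Bigl(\partial_tX(t_n)-\frac{X(t_{n+1})-X(t_n)}k\Bigr).
\]
The second term of $\xi$ is $O(k)$ in $W^{1,\infty}(\bS)$. For the first term we use \eqref{eq:cmp-c}, the Lipschitz continuity of $u$, Lemma~\ref{lem:weight}, and \eqref{eq:cmp-d}. This gives
\begin{equation}\label{eq:xi}
|\xi|\le C\rho,\qquad \|\xi'\|_2\le C(\|e'\|_2+\|\rho\|_2)\le C\cA^{1/2}.
\end{equation}
Also, by \eqref{eq:cmp-c} and \eqref{eq:rho-size}, and because $u$ and $Ju_h$ have zero mean,
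\begin{equation}\label{eq:mean}
\Bigl|\int_\Om J\theta\,dx\Bigr|\le\|Ju^I-u\|_{L^1(\Om)}\le C(h+\|\rho\|_2^2)\le Ch .
\end{equation}

\subsection{Energy estimate}

\begin{lemma}\label{lem:energy}
There is $c_1>0$ such that, if \eqref{eq:small} holds at level $n<N$ and $k\eta^n\le c_1h^2$, then
\[
\|(e^{n+1})'\|_2^2+k\|\theta^n\|_h^2\le\|(e^n)'\|_2^2+Ck\cA^n .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:err2}, and by \eqref{eq:err1} with $v=\theta$,
\[
\|(e^{n+1})'\|_2^2-\|(e^n)'\|_2^2
=2k\bigl(-\|\theta\|_h^2-R(\theta)+\langle e',\xi'\rangle\bigr)+k^2\|(E\theta)'+\xi'\|_2^2 .
\]
Using \eqref{eq:R}, \eqref{eq:xi}, \eqref{eq:inverse}, and Young's inequality, we bound the right-hand side by
\[
-\tfrac32k\|\theta\|_h^2+Ck^2h^{-2}\eta\,\|\theta\|_h^2+Ck\cA .
\]
It remains to choose $c_1$ with $Cc_1\le\frac12$.
\end{proof}

\subsection{Pointwise estimate by duality}

For $s_0\in\bS$, $\delta\ge\|\rho^n\|_\infty$, and $\sigma=\delta+|\cdot-X(s_0,t_n)|$, define at level $n$
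\[
\cE^n(s_0,\delta):=\int_\bS\Bigl(\frac{\rho+|e'|^2+\beta_\theta}{\sigma}+\frac{\rho\,|e'|}{\sigma^2}\Bigr)ds
+\int_\Om\omega_\sigma|D_h\theta|\,dx .
\]

\begin{lemma}\label{lem:dual}
Let $1\le m\le N$, and assume \eqref{eq:small} at the levels $n<m$. Let
\[
\max_{n<m}\|\rho^n\|_\infty\le\delta_*\le1,\qquad \delta_n:=\delta_*+\tfrac14(t_m-t_{n+1}).
\]
Then, for every $s_0\in\bS$,
\[
|P_{\delta_*}e^m(s_0)|\le Ck\sum_{n<m}\cE^n(s_0,\delta_n).
\]
\end{lemma}

\begin{proof}
Fix a unit vector $b$ and put $\phi^n:=\pi_{\delta_*+(t_m-t_n)/4}(\cdot-s_0)\,b$. Consider one level $n<m$. Write $\phi=\phi^{n+1}$, which is of the form \eqref{eq:case2} with $\delta=\delta_n$, and write $\cE=\cE^n(s_0,\delta_n)$. Since $\sigma\le C$, we have $h+\|e\|_1\le C\cE$. We first show that
\begin{equation}\label{eq:residual}
\Bigl|\Bigl\langle\frac{e^{n+1}-e^n}k,\phi\Bigr\rangle+\frac14\langle e^n,\Lambda\phi\rangle\Bigr|\le C\cE .
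\end{equation}

Let $z$ be the velocity in the flow of $\phi$ on the curve $X(\cdot,t_n)$, and let $z^I$ be its comparison velocity. By \eqref{eq:err2}, the definition of $R_\phi$, and \eqref{eq:err1} with $v=z^I$,
\[
\Bigl\langle\frac{e^{n+1}-e^n}k,\phi\Bigr\rangle
=-\langle e',(Ez^I)'\rangle-R(z^I)-R_\phi(\theta)+\bar\phi\cdot\int_\Om J\theta\,dx+\langle\xi,\phi\rangle .
\]
The last three terms are bounded by $C\cE$, by \eqref{eq:consistency}, \eqref{eq:mean}, and \eqref{eq:xi}.

For $R(z^I)$, note that $\beta_{z^I}\le C\rho/\sigma$ by \eqref{eq:cmp-a}, Lemma~\ref{lem:weight}(iii), and \eqref{eq:sigma}. Applying \eqref{eq:consistency} with the weight $1$, we get
\[
|R(z^I)|\le C\int_\Om\frac{\mathbf 1_\cN+h}{\sigma}\,dx+C\int_\bS\frac\rho\sigma\,ds
\le Ch+C\int_\bS\frac\rho\sigma\,ds\le C\cE .
\]

For the first term, $\langle e',(Ez^I)'\rangle=\langle e',(Jz^I\circ Y)'\rangle$ because $e'$ is piecewise constant. By \eqref{eq:cmp-d}, replacing $Jz^I\circ Y$ by $z\circ X$ changes this by at most $C\cE$. Finally, by Lemma~\ref{lem:principal},
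\[
-\langle e',(z\circ X)'\rangle=\langle e,(z\circ X)''\rangle=-\tfrac14\langle e,\Lambda\phi\rangle+O(\|e\|_1).
\]
This proves \eqref{eq:residual}.

Since $\phi^n=P_{k/4}\phi$ and $\Lambda^2=-\partial_s^2$, Taylor's formula gives
\[
\phi-\phi^n-\frac k4\Lambda\phi=\int_0^{k/4}\Bigl(\frac k4-r\Bigr)(P_r\phi)''\,dr .
\]
We have $|(P_r\phi)'|\le C\sigma^{-2}$ and $k\le\rho$. After an integration by parts, the product of the last expression with $e^n$ is therefore at most
\[
Ck^2\int_\bS|e'|\sigma^{-2}\,ds\le Ck\cE .
\]
Combining this with \eqref{eq:residual}, we obtain
\[
|\langle e^{n+1},\phi^{n+1}\rangle-\langle e^n,\phi^n\rangle|\le Ck\,\cE^n(s_0,\delta_n).
\]
We sum over $n<m$ and use $e^0=0$ and $\langle e^m,\phi^m\rangle=b\cdot P_{\delta_*}e^m(s_0)$.
\end{proof}

\subsection{Convergence of the scheme}

\begin{theorem}\label{thm:main}
Let $X\in C^\infty(\bS\times[0,T];\R^2)$ solve \eqref{eq:peskin}, and let each $X(\cdot,t)$ project to an embedding in $\Om$. Assume (A1)--(A3) and $H\le C_0h$. There are positive constants $c_0$, $h_0$, and $C$, depending only on $X$, $T$, and $C_0$, such that for $h\le h_0$ and $k\le c_0h$ the solution of \eqref{eq:scheme} satisfies
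\begin{subequations}
\begin{gather}
\max_{n\le N}\|Y^n-X(t_n)\|_{L^\infty(\bS)}\le Ch\ell_h,\label{eq:main-a}\\
\max_{n\le N}\|Y^n-X(t_n)\|_{L^1(\bS)}\le Ch,\label{eq:main-b}\\
\max_{n\le N}\|(Y^n-X(t_n))'\|_{L^2(\bS)}^2
+k\sum_{n<N}\|\na(Ju_h^n-u(t_n))\|_{L^2(\Om)}^2\le Ch .\label{eq:main-c}
\end{gather}
\end{subequations}
\end{theorem}

\begin{proof}
\emph{Step 1: integration along the curve.}
Suppose that
\begin{equation}\label{eq:hyp}
\cA^n\le h^{4/5}\quad\text{and}\quad k\cA^n\le c_1h^2\qquad\text{for all }n<m .
\end{equation}
Summing Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:energy-sum}
\|(e^m)'\|_2^2+k\sum_{n<m}\|\theta^n\|_h^2\le Ck\sum_{n<m}\cA^n .
\end{equation}
By \eqref{eq:rho-size}, Lemma~\ref{lem:dual} applies with $\delta_*=h^{1/2}$. We integrate $\cE^n(s_0,\delta)$ with respect to $s_0$, using Fubini's theorem and Lemma~\ref{lem:kernel}. With $L_\delta:=1+|\ln\delta|$, this gives
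\[
\begin{aligned}
\int_\bS\cE^n(s_0,\delta)\,ds_0
&\le CL_\delta\bigl(\cA+\|\beta_\theta\|_1\bigr)+C\delta^{-1}\|\rho\|_2\|e'\|_2\\
&\quad+C\int_\Om\Bigl(L_\delta\mathbf 1_\cN+\frac h{\delta+d_\gamma}\Bigr)|D_h\theta|\,dx .
\end{aligned}
\]
Here $\|\rho\|_2^2\le C\delta\cA$, $|\cN|\le C\cA$, and $h\delta^{-1/2}\le\cA^{1/2}$. By \eqref{eq:trace1}, Young's inequality, and $L_\delta^2\le C\delta^{-1/2}$, we find
\[
\int_\bS\cE^n(s_0,\delta)\,ds_0
\le C\delta^{-1/2}\cA+CL_\delta\cA^{1/2}\|\theta\|_h
\le C\delta^{-1/2}\cA^n+C\|\theta^n\|_h^2 .
\]
Moreover, $\delta_n\ge\frac14(t_m-t_n)$, and Parseval's identity gives
\[
\|e^m-P_{\delta_*}e^m\|_1\le C\delta_*\|(e^m)'\|_2\le C\bigl(h+\|(e^m)'\|_2^2\bigr).
\]
Combining these bounds with \eqref{eq:energy-sum}, we conclude that \eqref{eq:hyp} implies
\begin{equation}\label{eq:volterra}
\cA^m\le C_1h+C_1k\sum_{n<m}(t_m-t_n)^{-1/2}\cA^n .
\end{equation}
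The constant $C_1\ge1$ depends only on $X$, $T$, and $C_0$.

\emph{Step 2: induction.}
Choose $\lambda>0$ with $C_1\int_0^\infty t^{-1/2}\exp(-\lambda t)\,dt\le\frac12$. Put
\[
A:=2C_1\exp(\lambda T),\qquad c_0:=\min\{1,c_1/A\},
\]
and take $h_0$ so small that $Ah_0^{1/5}\le1$. We claim that $\cA^n\le2C_1h\exp(\lambda t_n)$ for all $n\le N$. This holds for $n=0$, since $\cA^0=h$. If it holds for all $n<m$, then \eqref{eq:hyp} is satisfied. The function $t^{-1/2}\exp(-\lambda t)$ is decreasing, so \eqref{eq:volterra} gives
\[
\cA^m\le C_1h+C_1h\exp(\lambda t_m)\le 2C_1h\exp(\lambda t_m).
\]
This proves the claim. Together with \eqref{eq:energy-sum}, we have
\begin{equation}\label{eq:first-order}
\max_{n\le N}\cA^n+k\sum_{n<N}\|\theta^n\|_h^2\le Ch .
\end{equation}
Now $\|IX-X\|_{W^{1,\infty}(\bS)}\le Ch$, and by \eqref{eq:local} and \eqref{eq:cmp-b},
\[
\|\na(Ju_h-u)\|_{L^2(\Om)}\le C\|\theta\|_h+C\cA^{1/2}.
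\]
This proves \eqref{eq:main-b} and \eqref{eq:main-c}.

\emph{Step 3: the maximum norm.}
We apply Lemma~\ref{lem:dual} again, this time with
\[
\delta_*:=\max_{n\le N}\|\rho^n\|_\infty\in[h,h^{1/2}].
\]
For $\delta\ge\delta_*$ we have
\[
\|\sigma^{-1}\|_2\le C\delta^{-1/2},\qquad\|\sigma^{-2}\|_2\le C\delta^{-3/2},\qquad
\|\omega_\sigma\|_{L^2(\Om)}^2\le C\frac{\delta_*}\delta+C\frac{h^2}{\delta^2}\le C\frac{\delta_*}\delta .
\]
Hence, by \eqref{eq:first-order} and \eqref{eq:trace2},
\[
\cE^n(s_0,\delta)\le Ch\delta^{-1}+C\delta_*h^{1/2}\delta^{-3/2}+C(\delta_*+h\ell_h)^{1/2}\delta^{-1/2}\|\theta^n\|_h .
\]
Since $k\le h\le\delta_*$, we have $k\sum_n\delta_n^{-1}\le C\ell_h$ and $k\sum_n\delta_n^{-3/2}\le C\delta_*^{-1/2}$. The Cauchy--Schwarz inequality and \eqref{eq:first-order} now give
\[
\|P_{\delta_*}e^m\|_\infty\le Ch\ell_h+C(\delta_*h\ell_h)^{1/2}.
\]
Summing the Fourier series, we also find
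\[
\|e^m-P_{\delta_*}e^m\|_\infty\le C\delta_*^{1/2}\|(e^m)'\|_2\le C(\delta_*h)^{1/2}.
\]
Taking the maximum over $m$ and recalling that $\eta^m\le Ch$, we arrive at
\[
\delta_*\le Ch\ell_h+C(\delta_*h\ell_h)^{1/2}.
\]
Thus $\delta_*\le Ch\ell_h$, which proves \eqref{eq:main-a}.
\end{proof}

\begin{corollary}\label{cor:velocity}
Under the assumptions of Theorem~\ref{thm:main},
\[
\max_{n\le N}\|Ju_h^n-u(t_n)\|_{L^1(\Om)}\le Ch\ell_h .
\]
\end{corollary}

\begin{proof}
Fix $n$. By \eqref{eq:mean}, it suffices to bound $J\theta$. Taking $v=\theta$ in \eqref{eq:err1} and using \eqref{eq:inverse}, \eqref{eq:R}, and $\cA\le Ch$, we obtain $\|\theta\|_h\le C$.

Let $|f|\le1$, and let $f_h$ be the convolution of $f$ with an even mollifier of width $h$. Then
\[
|(f-f_h,J\theta)|\le Ch\|\na J\theta\|_{L^1(\Om)}\le Ch .
\]
Let $(z,q)=(G*f_h,Q*f_h)$. The mollified kernels $D^2G$ and $\na Q$ are bounded by $C(|x|+h)^{-2}$, so
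\[
\|z\|_{W^{1,\infty}(\Om)}\le C,\qquad \|D^2z\|_{L^\infty(\Om)}+\|\na q\|_{L^\infty(\Om)}\le C\ell_h .
\]
By the Stokes equation for $z$, (A2), (A3), \eqref{eq:mean}, and then \eqref{eq:err1},
\[
(f_h,J\theta)=(D_h\Pi z,D_h\theta)+O(h\ell_h)
=-\langle e',(J\Pi z\circ Y)'\rangle-R(\Pi z)+O(h\ell_h).
\]
Since $|D_h\Pi z|+|\na J\Pi z|\le C$, \eqref{eq:consistency} gives $|R(\Pi z)|\le C\cA$. The computation that proved \eqref{eq:cmp-d} gives $|(J\Pi z\circ Y-z\circ X)'|\le C\ell_h(|e'|+\rho)$. Therefore
\[
|\langle e',(J\Pi z\circ Y)'\rangle|\le|\langle e,(z\circ X)''\rangle|+C\ell_h\cA\le C\ell_h\cA\le Ch\ell_h .
\]
Taking the supremum over $f$ completes the proof.
\end{proof}

\begin{remark}
The theorem concerns two-dimensional periodic Stokes flow and a linear elastic law. It does not cover fluid inertia, nonlinear tension, or membranes in three dimensions. The constant $c_0$ in the time step restriction depends on the exact solution and on $T$. We do not know whether the factor $\ell_h$ can be removed.
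\end{remark}

\appendix
\section{Appendix: Verification of the hypotheses on the fluid solver}\label{app}

\subsection{Finite differences}

Let $1/h$ be an integer and $\delta_h(x)=h^{-2}\varphi(x_1/h)\varphi(x_2/h)$. We assume that $\varphi$ is Lipschitz, has compact support, and satisfies
\begin{equation}\label{eq:moments}
\sum_{j\in\Z}\varphi(r-j)=1,\qquad\sum_{j\in\Z}(r-j)\varphi(r-j)=0\qquad\text{for all }r\in\R .
\end{equation}
Peskin's four-point function \cite{Peskin02} and the hat function are examples.

Let $\mathbf e_1,\mathbf e_2$ be the coordinate vectors, and let
\[
\partial_l^hv(y):=h^{-1}\bigl(v(y+\tfrac h2\mathbf e_l)-v(y-\tfrac h2\mathbf e_l)\bigr).
\]
The component $v^i$ is defined on a grid $\mathbb G_i$, and we consider two arrangements.
\begin{itemize}
\item \emph{Staggered.} Here $\mathbb G_1=h\Z^2+\frac h2\mathbf e_2$ and $\mathbb G_2=h\Z^2+\frac h2\mathbf e_1$. The space $V_h$ is defined by $\partial_1^hv^1+\partial_2^hv^2=0$.
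\item \emph{Collocated.} Here $\mathbb G_1=\mathbb G_2=h\Z^2$. The space $V_h$ is defined by $\partial_1^{2h}v^1+\partial_2^{2h}v^2=0$.
\end{itemize}
Let $Q_y$ be the square of side $h$ centered at $y$. Define
\[
(Jv)^i(x):=h^2\sum_{y\in\mathbb G_i}v^i(y)\delta_h(x-y),
\qquad
(D_hv)_{il}:=\sum_{y\in\mathbb G_i+\frac h2\mathbf e_l}\partial_l^hv^i(y)\,\mathbf 1_{Q_y}.
\]
Then $(D_hu,D_hv)$ is the bilinear form of the five-point Laplacian, and \eqref{eq:scheme} is equivalent to \eqref{eq:classical} with a mean-zero velocity.

Put $\tilde\varphi(r):=\sum_{j\ge0}\varphi'(r-\frac12-j)$. By \eqref{eq:moments}, this function is bounded and has compact support. It satisfies
\[
\tilde\varphi(r+\tfrac12)-\tilde\varphi(r-\tfrac12)=\varphi'(r).
\]
Multiplying by $r$ and integrating shows that $\int\tilde\varphi=\int\varphi=1$. Summation by parts now gives
\begin{equation}\label{eq:gradJ}
\partial_l(Jv)^i(x)=\sum_{y\in\mathbb G_i+\frac h2\mathbf e_l}\partial_l^hv^i(y)\,\kappa_l\Bigl(\frac{x-y}h\Bigr),
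\end{equation}
where $\kappa_1=\tilde\varphi\otimes\varphi$ and $\kappa_2=\varphi\otimes\tilde\varphi$. This implies (A1).

The function $\kappa_l((\cdot-y)/h)-\mathbf 1_{Q_y}$ is bounded, is supported within distance $Ch$ of $y$, and has zero mean. Hence \eqref{eq:gradJ} also gives the bound for $\Sigma$ in (A3). Taking $\Sigma=q\,\mathrm{Id}$ reduces the bound for $q$ to an estimate of $(q,\operatorname{tr}D_hv)$. On the staggered grid this term vanishes. On the collocated grid, let $q_y$ be the mean of $q$ over $Q_y$. Multiply the divergence constraint at $x\in h\Z^2$ by $h^2q_x$, sum over $x$, and subtract. We obtain
\[
(q,\operatorname{tr}D_hv)=h^2\sum_{i}\sum_{y\in\mathbb G_i+\frac h2\mathbf e_i}\partial_i^hv^i(y)
\Bigl(q_y-\tfrac12q_{y+\frac h2\mathbf e_i}-\tfrac12q_{y-\frac h2\mathbf e_i}\Bigr),
\]
which has the required bound.

For (A2), let $(\Pi w)^i(y)$ be the mean of $w^i$ over the segment centered at $y$ and orthogonal to $\mathbf e_i$. Its length is $h$ on the staggered grid and $2h$ on the collocated grid. The divergence theorem shows that $\Pi w\in V_h$. The operators $J\Pi$ and $D_h\Pi$ are local, and by \eqref{eq:moments} they are exact on affine functions. On $B_{C_0h}(x)$, the field $w$ differs from a suitable affine function by at most $Ch\osc_h\na w(x)$. Subtracting this function proves (A2).

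\subsection{Finite elements}

Consider a periodic, shape-regular, quasi-uniform triangulation of $\Om$, with the MINI element or the $P_2$--$P_0$ element \cite{BBF}. Let $V_h$ be the space of discretely divergence-free velocities, let $J$ be the identity, and let $D_h=\na$. Then \eqref{eq:scheme} is the method of \cite{BG,BGH} for steady Stokes flow, with point forces at the markers.

Condition (A1) is the inverse inequality. In (A3) the first term vanishes. For the second, $(q,\dv v)=(q-q_h,\dv v)$, where $q_h$ is the Cl\'ement interpolant or the elementwise mean of $q$, and $|q-q_h|\le C\osc_hq$.

For (A2), take the piecewise linear interpolant of $w$ and add element bubbles (MINI) or edge bubbles ($P_2$--$P_0$), chosen so that the means of $w$ over elements or edges are matched. The result lies in $V_h$ when $\dv w=0$. This operator is local, bounded in the maximum norm, and exact on affine functions, so (A2) follows as above. The same argument applies to any pair with a Fortin operator that has these three properties and whose pressure space contains the piecewise constant or the continuous piecewise linear functions.

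\end{document}
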